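\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{restated}[1]{\par\medskip\noindent\textbf{#1.}\itshape}{\par\medskip}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathcal G}
\newcommand{\DC}{\Delta_{\mathcal C}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{A Counterexample to the Circuit Diameter Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A circuit walk in a polyhedron takes steps of maximal length along potential edge directions. The circuit diameter conjecture asserts that in dimension $d$, with $f$ facets, any vertex can be reached from any other in at most $f-d$ such steps. Borgwardt, Stephen and Yusun related this conjecture to its $d$-step and non-revisiting variants.

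We show that all of these statements are false, even for bounded polytopes: there is a simple rational Dantzig figure of dimension $39$, with $78$ facets, whose circuit diameter is at least $40$. The proof has two parts. The first is a circuit version of Santos' strong $d$-step theorem, in which a perturbed product with a simplex takes the place of the wedge. The second is a $6$-dimensional spindle in which no circuit walk from the first apex to the second gains a facet of the target in every step and keeps it. Neither part uses a computer.

It follows that the bound $f-d$ can be exceeded by a factor of $\frac{40}{39}$ in arbitrarily high dimension, and that it fails whenever $40\le f-d\le\max\{d,d^2/156\}$.
\end{abstract}

\section{Introduction}

The number of edges needed to travel between two vertices of a polyhedron limits how fast any version of the simplex method can be. Hirsch conjectured that $f-d$ edges always suffice in a $d$-dimensional polyhedron with $f$ facets. Klee and Walkup \cite{kw} refuted this for unbounded polyhedra, and Santos \cite{santos} for polytopes; smaller examples were then found by Matschke, Santos and Weibel \cite{msw}. Recently, even a disproof of the polynomial Hirsch conjecture has been reported; see the account in \cite{cw}.

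Such examples leave open whether the restriction to edges is to blame. Borgwardt, Finhold and Hemmecke \cite{bfh} introduced \emph{circuit walks}, which may pass through the interior of the polyhedron, and conjectured that these walks obey the Hirsch bound. In this paper we disprove their conjecture.

\subsection{Circuit walks}

Let $P=\{z\in\R^d: Az\ge b\}$ be pointed and full-dimensional, with one row $a_i$ of $A$ for each facet. A nonzero vector $g$ is a \emph{circuit} of $P$ if $Ag$ has minimal support among the vectors $Ax$ with $x\ne0$. Equivalently,
\begin{equation}\label{eq:circuit}
\{x: a_ix=0\text{ for all $i$ with }a_ig=0\}=\R g .
\end{equation}
We do not normalize circuits; up to positive scaling there are finitely many. The notion is invariant under affine isomorphisms, so we also use it for polyhedra that are full-dimensional in an affine subspace.

A step from $y\in P$ to $y'\in P$ \emph{enters} a facet, or the corresponding row, if the facet contains $y'$ but not $y$. A nonzero step enters some facet exactly when it cannot be prolonged inside $P$. A \emph{circuit walk of length $k$} is a sequence $z^0,\dots,z^k$ in $P$ such that each difference $z^j-z^{j-1}$ is a circuit and each step enters a facet. The \emph{circuit distance} from a vertex $u$ to a vertex $v$ is the least length of a circuit walk from $u$ to $v$, and the largest such distance is the \emph{circuit diameter} $\DC(P)$. We write $\DC(f,d)$ for the maximum over $d$-dimensional polyhedra with $f$ facets, and $\DC^b(f,d)$ for the maximum over the bounded ones.

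\begin{conjecture}[Circuit diameter conjecture \cite{bfh}]
$\DC(f,d)\le f-d$ for all $f\ge d$.
\end{conjecture}

Borgwardt, Stephen and Yusun \cite{bsy} studied circuit analogues of the equivalences of Klee and Walkup. They call a walk \emph{non-revisiting} if each step enters a facet that contains no earlier point of the walk. They call a polyhedron \emph{$\mathcal C$-simple} if its shortest circuit walks between vertices enter only one facet per step. Their main theorem is the chain $(2)\Leftrightarrow(1)\Rightarrow(3)\Leftrightarrow(4)$ for the following statements.
\begin{enumerate}[(1)]
\item In a $\mathcal C$-simple polyhedron, each vertex can be reached from each other vertex by a non-revisiting circuit walk.
\item The same holds for $\mathcal C$-simple $d$-dimensional polyhedra with $2d$ facets.
\item $\DC(f,d)\le f-d$ for all $f\ge d$.
\item $\DC(2d,d)\le d$ for all $d$.
\end{enumerate}
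They also single out a special case of (4). A \emph{spindle} is a polytope with two vertices $u,v$, its \emph{apices}, such that each facet contains exactly one of them. A $d$-dimensional spindle with $2d$ facets is a (bounded) \emph{Dantzig figure}. The Dantzig figure conjecture of \cite{bsy} predicts that its apices are at circuit distance at most $d$.

Earlier results were all consistent with these conjectures. The bound $f-d$ holds if steps need not be maximal \cite{bdf}. One has $\DC(8,4)=4$, so the Klee--Walkup polyhedron is not a counterexample \cite{bsy}. Black, Borgwardt and Brugger \cite{bbb} showed that the apices of the $5$-dimensional spindles behind the counterexamples in \cite{santos,msw} are at circuit distance at most $5$, and asked whether this distance can ever exceed the dimension of a spindle. General upper bounds are known in terms of circuit imbalances \cite{dknv} and straight line complexity \cite{dkk}. Natura \cite{natura} proved the bound $O(m^2\log m)$ with $m=f-d$, and recorded the conjecture itself as open.

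\subsection{Our contributions}

Our main result is the following.

\begin{theorem}\label{thm:main}
There is a simple, rational, bounded Dantzig figure of dimension $39$ in which the circuit distance from one apex to the other is at least $40$. In particular, $\DC^b(78,39)\ge40$.
\end{theorem}

This answers the question of \cite{bbb}, and it decides every statement in the main theorem of \cite{bsy}.

\begin{corollary}\label{cor:all}
Statements (1)--(4) and the Dantzig figure conjecture are false, even when restricted to bounded polytopes.
\end{corollary}

The proof is organized around a class of walks named in \cite{bgkls}.

\begin{definition}[Direct walk]
A walk is \emph{direct} if each of its steps enters a facet that contains all later points of the walk.
\end{definition}

We follow the plan of Santos \cite{santos}: find an obstruction in a degenerate spindle of low dimension, and lift it to a Dantzig figure. Both halves need a new argument for circuits. Santos lifts by wedging, but it was shown in \cite{bsy} that circuit walks in a wedge need not project to circuit walks. We use a perturbed product with a simplex instead, at the price of one more dimension.

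\begin{theorem}[Strong $d$-step theorem for circuits]\label{thm:lift}
Let $P$ be a $d$-dimensional spindle with $f$ facets and apices $u,v$ that has no direct circuit walk from $u$ to $v$. Then there is a simple bounded Dantzig figure of dimension $D=f-d+1$ in which the circuit distance from one apex to the other exceeds $D$. It can be chosen rational if $P$ is rational.
\end{theorem}

We then construct a spindle to which this applies.

\begin{theorem}\label{thm:spindle}
There is a rational $6$-dimensional spindle with $44$ facets and apices $u,v$ that has no direct circuit walk from $u$ to $v$.
\end{theorem}

As in the prismatoids of \cite{santos,msw}, the idea is to make every way of starting a walk incompatible with every way of finishing it. The added difficulty is that each facet used for this purpose creates new circuits. We control them by making the facets almost parallel on the faces where they matter.

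Finally, we extend the counterexample to other parameters.

\begin{theorem}\label{thm:range}
We have $\DC^b(2d,d)\ge d+\lfloor d/39\rfloor$ for all $d\ge1$. Moreover, $\DC^b(f,d)>f-d$ whenever $40\le f-d\le\max\{d,\,d^2/156\}$.
\end{theorem}

The paper is arranged as follows.
\begin{itemize}
\item Short walks in generic Dantzig figures are direct, and spindles can be lifted without creating direct walks (Theorem~\ref{thm:lift}). \emph{(Section~\ref{sec:lift})}
\item A spindle without a direct circuit walk (Theorem~\ref{thm:spindle}). \emph{(Section~\ref{sec:spindle})}
\item The failure of the conjectures (Theorems~\ref{thm:main} and~\ref{thm:range}, Corollary~\ref{cor:all}). \emph{(Section~\ref{sec:conj})}
\item Questions that remain open. \emph{(Section~\ref{sec:disc})}
\end{itemize}

\section{Direct Walks and Dantzig Figures}\label{sec:lift}

In Section~\ref{sec:generic} we show that, for generic right-hand sides, a walk has to spend a separate step on each new facet of its target. In Section~\ref{sec:product} we use this to prove Theorem~\ref{thm:lift}.

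\subsection{Generic right-hand sides}\label{sec:generic}

Perturbing the right-hand side to prevent coincidences is the idea behind $\mathcal C$-simplicity in \cite{bsy}. We prove the version that we need. For later use we allow any finite set $\G$ of nonzero directions: a \emph{$\G$-walk} is defined like a circuit walk, except that its steps are positive multiples of elements of $\G$.

\begin{lemma}\label{lem:generic}
Fix a matrix $A$, a set $V$ of its rows, the values $b_i$ for $i\notin V$, a point $u$, a finite set $\G$ and an integer $N$. For all $(b_i)_{i\in V}$ outside a finite union of affine hyperplanes, the following holds. Consider a $\G$-walk of length $k\le N$ in $\{z:Az\ge b\}$ from $u$ to a point at which all rows in $V$ are tight.
\begin{enumerate}[(i)]
\item If $i_j$ is any row entered in step $j$, for $j=1,\dots,k$, then $V\subseteq\{i_1,\dots,i_k\}$.
\item If $k\le|V|$, then the walk is direct.
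\end{enumerate}
\end{lemma}

\begin{proof}
Consider a sequence $(g^1,i_1),\dots,(g^k,i_k)$ with $0\le k\le N$, $g^j\in\G$ and $a_{i_j}g^j<0$. Define
\[
z^0=u,\qquad z^j=z^{j-1}+\frac{b_{i_j}-a_{i_j}z^{j-1}}{a_{i_j}g^j}\,g^j .
\]
A walk from $u$ that uses these directions and enters these rows consists of exactly these points. The point $z^k$ is an affine function of $b$. If $i\in V\setminus\{i_1,\dots,i_k\}$, then $z^k$ does not depend on $b_i$, so $a_iz^k=b_i$ is a nontrivial affine equation in the variable right-hand sides. We exclude the finitely many hyperplanes that arise in this way. This gives (i).

If $k\le|V|$, then by (i) every choice of $i_1,\dots,i_k$ lists the elements of $V$ without repetition. Suppose that row $i_j$ fails to be tight at some point after step $j$. As it is tight at the end, a later step enters it again. Choosing $i_j$ for both steps gives a list with a repetition, a contradiction.
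\end{proof}

\subsection{A replacement for the wedge}\label{sec:product}

A circuit of a product of polyhedra moves in only one factor. This remains almost true if the right-hand side of the first factor depends slightly on the point in the second.

\begin{lemma}\label{lem:coupled}
Let $P=\{z:Az\ge b\}$ be pointed and let $C$ be a matrix. There is a constant $\kappa=\kappa(A,C)$ with the following property. Let $\epsilon>0$, and let $(g,h)$ be a circuit of a polyhedron in variables $(z,s)$ given by $Az+\epsilon Cs\ge b'$ and by constraints on $s$ alone. If $h=0$, then $g$ is a circuit of $P$. If $h\ne0$, then $\|g\|\le\kappa\epsilon\|h\|$.
\end{lemma}

\begin{proof}
Let $Z$ be the set of rows on which $Ag+\epsilon Ch$ vanishes. If $A_Zx=0$, then every constraint that vanishes on $(g,h)$ also vanishes on $(x,0)$. By \eqref{eq:circuit}, $(x,0)$ is then a multiple of $(g,h)$.

For $h=0$ this says that $\ker A_Z=\R g$, so $g$ is a circuit of $P$. For $h\ne0$ it says that $\ker A_Z=\{0\}$. Then $A_B$ is invertible for some $B\subseteq Z$, and $g=-\epsilon A_B^{-1}C_Bh$. Let $\kappa$ be the largest norm of the finitely many matrices $A_B^{-1}C_B$.
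\end{proof}

\begin{restated}{Theorem~\ref{thm:lift}}
Let $P$ be a $d$-dimensional spindle with $f$ facets and apices $u,v$ that has no direct circuit walk from $u$ to $v$. Then there is a simple bounded Dantzig figure of dimension $D=f-d+1$ in which the circuit distance from one apex to the other exceeds $D$. It can be chosen rational if $P$ is rational.
\end{restated}

\begin{proof}
Let $P=\{z:Az\ge b\}$, and let $U$ and $V$ be the sets of rows tight at $u$ and at $v$. Choose subsets $U_0\subseteq U$ and $V_0\subseteq V$, each consisting of $d$ linearly independent rows. Introduce a variable $s_i$ for each row $i\notin U_0\cup V_0$, and two more variables $s_U$ and $s_V$. These $f-2d+2$ variables form a vector $s$. The pairs $(z,s)$ in which the entries of $s$ sum to $1$ form an affine space of dimension $D$. In this space, for rational $0<\epsilon\le1$, consider the $2D$ inequalities
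\[
\begin{aligned}
a_iz&\ge b_i &&(i\in U_0\cup V_0),\\
a_iz+\epsilon(s_i-s_U)&\ge b_i &&(i\in U\setminus U_0),\\
a_iz+\epsilon(s_i-s_V)&\ge b_i &&(i\in V\setminus V_0),\\
s&\ge0 .
\end{aligned}
\]

Let $s^u$ have equal entries at $s_U$ and at the $s_i$ with $i\in U\setminus U_0$, and zeros elsewhere. All terms involving $\epsilon$ vanish at $\hat u=(u,s^u)$. So $\hat u$ is feasible, and it makes exactly $|U|+(|V|-d+1)=D$ inequalities tight. These are linearly independent, because they determine $\hat u$: the rows in $U_0$ give $z=u$, the other rows in $U$ give $s_i=s_U$, and the remaining entries of $s$ are zero. The point $\hat v=(v,s^v)$, defined symmetrically, makes exactly the other $D$ inequalities tight, and these are also linearly independent.

Now perturb the right-hand sides of the $D$ inequalities tight at $\hat v$, and let $\hat v_\epsilon$ be the new point at which they are all tight. We take the perturbation so small that the right-hand sides and $\hat v$ move by at most $\epsilon$, and that the strict inequalities at both points stay strict. Call the resulting polyhedron $Q_\epsilon$. Each inequality is tight at exactly one of the simple vertices $\hat u,\hat v_\epsilon$, and hence defines a facet. All $Q_\epsilon$ lie in a common bounded set: the vector $s$ is bounded uniformly, so $Az$ is bounded below uniformly, and $P$ is a polytope. Thus $Q_\epsilon$ is a bounded Dantzig figure.

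By Lemma~\ref{lem:generic}(ii), we can choose the perturbation so that every circuit walk of length at most $D$ from $\hat u$ to $\hat v_\epsilon$ is direct. We can also make $Q_\epsilon$ simple. Indeed, a linear dependence among $D+1$ of the normals must involve a perturbed inequality, so these $D+1$ inequalities can be tight simultaneously only for perturbations in a hyperplane. As we avoid only finitely many hyperplanes, the perturbation can be rational.

Suppose that every $Q_\epsilon$ has a circuit walk $(z^0,s^0),\dots,(z^k,s^k)$ from $\hat u$ to $\hat v_\epsilon$ with $k\le D$. These walks are direct. For each step $j$, choose an inequality $i_j$ that it enters and that stays tight afterwards. Pass to a sequence $\epsilon\to0$ along which $k$ and all $i_j$ are constant, each $z^j$ converges to a point $\bar z^j$, and each step $j$ is of one of two kinds throughout the sequence:
\begin{enumerate}[(a)]
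\item $s^j\ne s^{j-1}$;
\item $s^j=s^{j-1}$, and $z^j-z^{j-1}$ is a positive multiple of a fixed circuit $g^j$ of $P$.
\end{enumerate}
This is possible by Lemma~\ref{lem:coupled}. The points $\bar z^j$ lie in $P$, with $\bar z^0=u$ and $\bar z^k=v$.

In case (a), Lemma~\ref{lem:coupled} gives $\bar z^j=\bar z^{j-1}$. In case (b), $i_j$ is a row of $A$ with $a_{i_j}g^j<0$. In the limit, $\bar z^j-\bar z^{j-1}$ is a nonnegative multiple of $g^j$, and $a_{i_j}\bar z^l=b_{i_j}$ for all $l\ge j$. So every nonzero step of the sequence $\bar z^0,\dots,\bar z^k$ is a circuit of $P$ and enters a facet of $P$ that contains all later points. Deleting the zero steps leaves a direct circuit walk from $u$ to $v$, a contradiction.
\end{proof}

\section{A Spindle without a Direct Circuit Walk}\label{sec:spindle}

Our spindle is a cone over a product $K$ of two triangles and a segment, closed off by an almost flat cap of $36$ facets through $v$. Informally, it works as follows. The first step of a walk hits the cap near a vertex $w$ of $K$, in a thin facet reserved for $w$. The next two steps of a direct walk must enter the two facets on either side of it, and they essentially move only in the first triangle. The walk is then in a $3$-dimensional face that resembles a part of the prism formed by the other two factors. On this face, all remaining facets through $v$ nearly coincide with one plane. This plane depends on $w$, and we place it out of reach of a single step.

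\subsection{A planar image of a product of simplices}

Let $W$ be the $6$-dimensional space of vectors $z=(\alpha,\beta,\gamma)\in\R^3\times\R^3\times\R^2$ whose three \emph{blocks} $\alpha,\beta,\gamma$ have the same sum. We denote this sum by $t(z)$, and set
\[
K=\{z\in W: z\ge0,\ t(z)=1\},\qquad
v=\left(\tfrac13,\tfrac13,\tfrac13;\ \tfrac13,\tfrac13,\tfrac13;\ \tfrac12,\tfrac12\right).
\]
The polytope $K$ has $18$ vertices, each with a single $1$ in every block, and $v$ is their average. If the vertex $w$ has $\beta_k=\gamma_l=1$, we define the linear form
\[
\lambda_w(z)=\beta_k+\gamma_l-\tfrac56\,t(z).
\]
Then $\lambda_w(w)=\frac76$ and $\lambda_w(v)=0$.

A \emph{root} is a difference of two distinct unit vectors in the same block. A \emph{coordinate subspace} is a subspace of $\{z\in W:t(z)=0\}$ obtained by setting some of the eight coordinates to zero. It is the direct sum of its parts in the three blocks, and it has a basis of roots.

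\begin{lemma}\label{lem:pi}
There is a rational linear map $\pi:W\to\R^2$ with $\pi(v)=0$ and the following properties.
\begin{enumerate}[(i)]
\item The images of two distinct vertices of $K$ are linearly independent. So are the images of a vertex and a root.
\item The map $\pi$ is injective on every coordinate subspace of dimension at most $2$.
\item Let $h$ lie in a coordinate subspace of dimension at most $2$, with $\|h\|_\infty\le1$. If $\pi(h)=c\,\pi(w)$ for a vertex $w$ and a number $c$ with $|c|\ge\frac12$, then $\lambda_w(h)=0$.
\item Let $h$ lie in a coordinate subspace of dimension at most $3$, with $\|h\|_\infty\le1$. If $\pi(h)=0$, then $|\lambda_w(h)|<\frac76$ for every vertex $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a small rational $\delta>0$, let $\pi(z)=M_1\alpha+\delta M_2\beta+\delta^2M_3\gamma$, where
\[
M_1=\begin{pmatrix}1&0&-1\\0&1&-1\end{pmatrix},\qquad
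M_2=\begin{pmatrix}1&0&-1\\0&3&-3\end{pmatrix},\qquad
M_3=\begin{pmatrix}1&-1\\3&-3\end{pmatrix}.
\]
The columns of each matrix sum to zero, so $\pi(v)=0$. The columns of $M_1$ have slopes $0,\infty,1$. The differences of two columns have slopes $-1,\frac12,2$ for $M_1$, slopes $-3,\frac32,6$ for $M_2$, and slope $3$ for $M_3$. These ten slopes are distinct.

(i) For a vertex $w$, the vector $\pi(w)$ is a column of $M_1$ plus $O(\delta)$. Let $w',w''$ be distinct vertices that first differ in block $k$. Then $\delta^{1-k}\pi(w'-w'')$ is a difference of two columns of $M_k$ plus $O(\delta)$. So $\pi(w)$ and $\pi(w'-w'')$ are linearly independent for small $\delta$. Taking $w''=w$ gives the first claim. The second follows because every root is a difference of vertices.

(ii) Roots have nonzero images, and the images of non-parallel roots have different slopes.

(iii) Write $h=(\alpha,\beta,\gamma)$. If $\beta=0$ and $\gamma=0$, we are done. Otherwise the part of the subspace in the first block has dimension at most $1$, so $M_1\alpha$ is a multiple of some difference $r$ of two columns of $M_1$. Then $\det(r,\pi(h))=O(\delta)$. But $|\det(r,c\,\pi(w))|\ge\frac12|\det(r,\pi(w))|$ stays bounded away from zero as $\delta\to0$. So this case does not occur for small $\delta$.

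(iv) Again write $h=(\alpha,\beta,\gamma)$. If $\gamma=0$, then $|\lambda_w(h)|\le1$. Otherwise $(\alpha,\delta\beta,0)$ lies in a coordinate subspace of dimension at most $2$ within the first two blocks. As in (ii), the fixed matrix $(M_1\ M_2)$ is injective on each such subspace. Since $M_1\alpha+M_2(\delta\beta)=-\delta^2M_3\gamma$, we get $\delta\beta=O(\delta^2)$. Hence $|\lambda_w(h)|\le1+O(\delta)$, which is less than $\frac76$ for small $\delta$.
\end{proof}

The map $\pi$ is fixed from now on.

\subsection{The spindle and its circuits}

Label the vertices of $K$ as $w_j$, $j\in\Z_{18}$, so that the directions of the vectors $x_j=\pi(w_j)$ are in cyclic order. These vectors are pairwise linearly independent and sum to zero. So they are the outer edge normals of a convex $18$-gon, for instance one circumscribed about a circle. After moving its edges slightly, we may assume that it is rational.

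Define points $p_i$, $i\in\Z_{36}$, by letting $p_{2j}$ be the midpoint, and $p_{2j-1},p_{2j+1}$ the endpoints, of the edge with normal $x_j$. After a rational translation, the origin is in the interior of the polygon and on no line through two of the $p_i$. It is convenient to add one more index $*$, with $p_*=0$.

Let $\xi_j(z)=\ip{x_j}{\pi(z)}/\ip{x_j}{x_j}$. For $\tau>0$ we define linear forms on $W$ by
\[
\phi_i(z)=
\begin{cases}
\ip{p_i}{\pi(z)} & \text{if $i$ is odd or $i=*$},\\
\ip{p_i}{\pi(z)}+\tau\,\xi_j(z)-\tau^2\lambda_{w_j}(z) & \text{if } i=2j,
\end{cases}
\qquad\quad \psi_i=t+\tau\phi_i .
\]
Note that $\psi_*=t$, and that $\psi_i(v)=1$ for all $i$. Our spindle is
\[
P_\tau=\{z\in W:\ z\ge0,\ \ \psi_i(z)\le1\text{ for all }i\in\Z_{36}\}.
\]
There is no inequality for the index $*$.

\begin{lemma}\label{lem:isspindle}
For all small $\tau>0$, the set $P_\tau$ is a $6$-dimensional spindle with $44$ facets and apices $u=0$ and $v$, and it is contained in $[0,2]^8$. Moreover, $\psi_{2j}(w_j)>\psi_i(w_j)>0$ for all $j$ and all $i\ne2j$.
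\end{lemma}

\begin{proof}
For small $\tau$ we have $\psi_i\ge\frac12$ on $K$. Hence $t\le2$ on $P_\tau$, which gives the containment. For $i=2j\pm1$ we have $\phi_{2j}(w_j)-\phi_i(w_j)=\tau-\frac76\tau^2>0$. For all other $i\ne 2j$ this difference tends to $\ip{p_{2j}-p_i}{x_j}>0$. This proves the last claim.

Near $0$, the polytope $P_\tau$ agrees with the cone over $K$. So it has dimension $6$, the point $0$ is a vertex, and the eight inequalities $z\ge0$ define facets. These facets avoid $v$.

For each $i\in\Z_{36}$ there is a $g\in W$ with $\psi_i(g)>\psi_{i'}(g)$ for all $i'\ne i$. For $i=2j$, take $g=w_j$. For odd $i$ and small $\tau$, take a fixed $g$ such that $p_i$ is the unique maximizer of $\ip{\cdot}{\pi(g)}$ over the polygon. For small $\theta>0$, the point $(v+\theta g)/\psi_i(v+\theta g)$ lies in $P_\tau$ and makes only the inequality $\psi_i\le1$ tight. So this inequality defines a facet, which contains $v$ and avoids $0$.

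It remains to see that $v$ is a vertex. Let $g=(\alpha,\beta,\gamma)\in W$ satisfy $\psi_i(g)=0$ for all $i\in\Z_{36}$. The points $p_i$ with odd $i$ affinely span the plane, so $\pi(g)=0$ and $t(g)=0$. The even indices then give $\beta_k+\gamma_l=0$ for all $k,l$. As the block sums vanish, $\beta=0$ and $\gamma=0$. Finally, $\alpha=0$ by Lemma~\ref{lem:pi}(ii).
\end{proof}

We write $F_i$ for the facet on which $\psi_i=1$. For a circuit $g$ of $P_\tau$, let
\[
I(g)=\{i\in\Z_{36}\cup\{*\}:\psi_i(g)=0\}.
\]
Circuits for which this set is small are close to combinations of few roots.

\begin{lemma}\label{lem:limit}
Along a sequence $\tau\to0$, let $g_\tau$ be circuits of $P_\tau$ that converge to a vector $h$ and have the same nonempty set $I=I(g_\tau)$. Then $h$ lies in a coordinate subspace of dimension at most $|I|$.
\end{lemma}

\begin{proof}
We may assume that all $g_\tau$ have the same zero coordinates. Let $E\subseteq W$ be the subspace on which these coordinates vanish. Then $h\in E$, and $t(h)=0$ because $t(g_\tau)=-\tau\phi_i(g_\tau)$ for $i\in I$. By \eqref{eq:circuit}, the equations $\psi_i=0$ with $i\in I\setminus\{*\}$ cut $E$ down to a line. So $\dim E\le|I\setminus\{*\}|+1$. If $*\in I$, this bound equals $|I|$. If $*\notin I$, then $t(g_\tau)\ne0$, so $\dim(E\cap\ker t)=\dim E-1\le|I|$.
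\end{proof}

\subsection{The first four steps of a direct walk}

\begin{restated}{Theorem~\ref{thm:spindle}}
There is a rational $6$-dimensional spindle with $44$ facets and apices $u,v$ that has no direct circuit walk from $u$ to $v$.
\end{restated}

\begin{proof}
We show that $P_\tau$ has no direct circuit walk from $0$ to $v$ once $\tau$ is small enough. A rational $\tau$ then gives the claim.

Suppose instead that, along a sequence $\tau\to0$, there are direct circuit walks $0=z^0,z^1,\dots,z^k=v$ in $P_\tau$. Let $g^n=z^n-z^{n-1}$ and $I_n=I(g^n)$. Step $n$ enters a facet that contains all later points, including $v$. So this facet is $F_{i_n}$ for some $i_n\in\Z_{36}$, and
\[
i_1,\dots,i_{n-1}\in I_n,\qquad i_n\notin I_n .
\]
In particular, the $i_n$ are distinct and $k\le36$. After passing to a subsequence, we may assume that $k$, the $i_n$ and the $I_n$ are constant, and that each $z^n$ converges to a point $\bar z^n$. Put $h^n=\bar z^n-\bar z^{n-1}$. All limits and $O$-terms below refer to $\tau\to0$, and $\tau$ is always taken small enough.

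\medskip\noindent\emph{The first step.}
The vector $g^1$ is nonnegative and nonzero, so $\psi_i(g^1)>0$ for all $i$. By \eqref{eq:circuit}, its zero coordinates alone determine it up to scaling. So it spans an extreme ray of the cone over $K$, that is, it is a positive multiple of some $w_j$. Shifting the labels, we may assume that $j=0$. By Lemma~\ref{lem:isspindle},
\[
i_1=0,\qquad z^1=w_0/\psi_0(w_0),\qquad \bar z^1=w_0 .
\]

\medskip\noindent\emph{Coordinates for the facet $F_0$.}
The rest of the walk stays in $F_0$. Put $\rho_i=\phi_0-\phi_i$. On $F_0$, the slack of the inequality $\psi_i\le1$ is $\tau\rho_i$. For $n\ge2$ and any index $i$, including $*$, we have $i\in I_n$ if and only if $\rho_i(g^n)=0$.

Write $\xi=\xi_0$, $\lambda=\lambda_{w_0}$ and $\sigma(z)=\ip{p_1-p_0}{\pi(z)}$. As $p_1-p_0$ is orthogonal to $x_0$, the numbers $\xi(z)$ and $\sigma(z)$ are linear coordinates for $\pi(z)$. If $\sigma(z)=0$, then $\pi(z)=\xi(z)x_0$. By the definition of the $\phi_i$,
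\begin{equation}\label{eq:near}
\rho_{\pm1}=\mp\sigma+\tau\xi-\tau^2\lambda .
\end{equation}
Call an index \emph{remote} if it is not $-1$, $0$ or $1$; in particular, $*$ is remote. For remote $i$ we have $c_i:=\ip{p_0-p_i}{x_0}>0$. If $y\in W$ stays bounded as $\tau\to0$, then
\begin{equation}\label{eq:remote}
\rho_i(y)=c_i\,\xi(y)+c_i'\,\sigma(y)+O\bigl(\tau\|\pi(y)\|\bigr)+O(\tau^2)\qquad\text{for remote }i,
\end{equation}
with constants $c_i'$ that do not depend on $\tau$. We record three consequences.

\begin{enumerate}[(A)]
\item \emph{On $F_0$ we have $|\sigma|\le\tau\xi-\tau^2\lambda$. Hence $\sigma(\bar z^n)=0$ for $n\ge1$. For $n\ge2$ we have $\pi(h^n)=\xi(h^n)x_0$ and $\|h^n\|_\infty\le1$.}

The inequality restates $\rho_{\pm1}\ge0$. The norm bound holds because $\psi_0(z^n)=1$ implies $\bar z^n\in K$ for $n\ge1$.

\item \emph{Let $y$ stay bounded, and let $\rho_i(y)=\rho_{i'}(y)=0$ for two distinct indices $i,i'\ne0$. If $\{i,i'\}=\{-1,1\}$, then $\sigma(y)=0$ and $\xi(y)=\tau\lambda(y)$. Otherwise $\pi(y)=O(\tau^2)$.}

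The first case follows from \eqref{eq:near}. In the second case, $p_0,p_i,p_{i'}$ are not collinear. If one index is $*$, this holds by our choice of origin. If not, it holds because three collinear boundary points of a convex polygon lie on a common edge. The two equations thus take the form $(M+O(\tau))\pi(y)=O(\tau^2)$, where $M$ is the invertible matrix with rows $p_0-p_i$ and $p_0-p_{i'}$.

\item \emph{If $n\ge2$ and $|I_n|\ge3$, then $\rho_{\pm1}(g^n)=O(\tau^2)$, and $\rho_i(g^n)=O(\tau)$ for remote $i$.}

Both cases of (B) give $\sigma(g^n)=O(\tau^2)$ and $\xi(g^n)=O(\tau)$. Now apply \eqref{eq:near} and \eqref{eq:remote}.
\end{enumerate}

\noindent\emph{The second step.}
We claim that
\begin{equation}\label{eq:second}
\xi(\bar z^2)\ge\tfrac12,\qquad\lambda(\bar z^2)=\tfrac76 .
\end{equation}
At $z^1$ we have $\sigma=0$, $\xi\to1$ and $\lambda\to\frac76$. So $\rho_{\pm1}(z^1)/\tau\to1$, and $\rho_i(z^1)\to c_i$ for remote $i$. If $|I_2|\ge3$, then by (C) all these quantities are still positive at $z^2$, contradicting $\rho_{i_2}(z^2)=0$. So $|I_2|\le2$. We apply Lemma~\ref{lem:limit} to $h^2$ in each of the three possible cases.
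\begin{itemize}
\item Let $I_2=\{0\}$. Then $h^2$ is a multiple of a root, and $\pi(h^2)$ is a multiple of $x_0$ by (A). Lemma~\ref{lem:pi}(i) gives $h^2=0$.
\item Let $I_2=\{0,i\}$ with $i$ remote. Passing to the limit in $\rho_i(g^2)=0$ gives $c_i\xi(h^2)=0$. So $\pi(h^2)=0$, and Lemma~\ref{lem:pi}(ii) gives $h^2=0$.
\item Let $I_2=\{0,i\}$ with $i=\pm1$. Then $\rho_i(z^2)=\rho_i(z^1)$, and \eqref{eq:near} gives
\[
2\xi(z^2)-2\tau\lambda(z^2)=\frac{\rho_i(z^1)}{\tau}+\frac{\rho_{-i}(z^2)}{\tau}.
\]
The first term on the right tends to $1$ and the second is nonnegative, so $\xi(\bar z^2)\ge\frac12$. By \eqref{eq:remote}, $i_2$ is not remote. Hence $i_2=-i$, the second term is zero, and $\xi(\bar z^2)=\frac12$. Thus $\pi(h^2)=-\frac12x_0$, and Lemma~\ref{lem:pi}(iii) gives $\lambda(h^2)=0$.
\end{itemize}
This proves \eqref{eq:second}. By \eqref{eq:remote} and \eqref{eq:second}, $\rho_i(z^2)$ has a positive limit for every remote $i$. In particular, $i_2=\pm1$ in all cases.

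\medskip\noindent\emph{The third step.}
Since $\lambda(v)=0$, the walk does not end at $z^2$. From $\rho_{i_2}(z^2)=0$ and \eqref{eq:near} we get $\rho_{-i_2}(z^2)/\tau\to2\xi(\bar z^2)\ge1$. If $|I_3|\ge3$, then (C) gives $\rho_i(z^3)>0$ for all $i\notin\{0,i_2\}$, contradicting $\rho_{i_3}(z^3)=0$. So $I_3=\{0,i_2\}$.

Both $\rho_{i_2}$ and $\rho_{i_3}$ vanish at $z^3$, so $\xi(\bar z^3)=0$ by (B). Hence $\xi(h^3)\le-\frac12$. Lemmas~\ref{lem:limit} and~\ref{lem:pi}(iii) give $\lambda(h^3)=0$, so that
\[
\lambda(\bar z^3)=\tfrac76 .
\]
Now (A) yields $\xi(z^3)\ge\tau\lambda(z^3)\ge\tau$. This rules out $\pi(z^3)=O(\tau^2)$. By (B), we conclude that $\{i_2,i_3\}=\{-1,1\}$.

\medskip\noindent\emph{The fourth step.}
The walk does not end at $z^3$ either, and $i_4$ must be remote. For $y=z^4$ and for $y=g^4$ we have $\rho_{\pm1}(y)=0$. So $\pi(y)=\tau\lambda(y)x_0$ by (B), and \eqref{eq:remote} becomes
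\begin{equation}\label{eq:flat}
\rho_i(y)/\tau=c_i\lambda(y)+O(\tau)\qquad\text{for every remote }i .
\end{equation}
Taking $y=z^4$ and $i=i_4$ gives $\lambda(\bar z^4)=0$, and so $\lambda(h^4)=-\frac76$. Taking $y=g^4$ in \eqref{eq:flat} then shows that $I_4$ contains no remote index. Thus $|I_4|=3$, and by Lemma~\ref{lem:limit} the vector $h^4$ lies in a coordinate subspace of dimension at most $3$. It also satisfies $\pi(h^4)=0$ and $\|h^4\|_\infty\le1$. Lemma~\ref{lem:pi}(iv) gives $|\lambda(h^4)|<\frac76$, a contradiction.
\end{proof}

\section{The Conjectures}\label{sec:conj}

We first combine the two previous sections, and then turn to other values of $f$ and $d$.

\subsection{The counterexample}

\begin{restated}{Theorem~\ref{thm:main}}
There is a simple, rational, bounded Dantzig figure of dimension $39$ in which the circuit distance from one apex to the other is at least $40$. In particular, $\DC^b(78,39)\ge40$.
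\end{restated}

\begin{proof}
Apply Theorem~\ref{thm:lift} to the spindle of Theorem~\ref{thm:spindle}. Here $D=44-6+1=39$.
\end{proof}

From now on, $Q$ denotes this Dantzig figure.

\begin{proof}[Proof of Corollary~\ref{cor:all}]
The polytope $Q$ refutes (3), (4) and the Dantzig figure conjecture. By \cite[Section 2.1]{bsy}, the right-hand side of any polyhedron can be perturbed to give a $\mathcal C$-simple polyhedron with the same dimension, the same number of facets, and at least the same circuit diameter. Applied to $Q$, this gives a $\mathcal C$-simple polytope with $d=39$, $f=78$ and circuit diameter at least $40$. A non-revisiting walk from a vertex has at most $f-d=39$ steps, since at least $d$ facets contain its starting point. So (1) and (2) fail for this polytope.
\end{proof}

The monotone circuit diameter conjecture (see \cite{bbb}) fails for $Q$ as well: take an objective function that is minimized only at the target apex.

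\subsection{Other dimensions and numbers of facets}

We use the product formula $\DC(P\times P')=\DC(P)+\DC(P')$ for pointed polyhedra \cite[Section 3.3]{bsy}. To go beyond $f=2d$, we also need polytopes with many facets that come close to the Hirsch bound. The next lemma is a circuit version of Klee's classical lower bound by repeated truncation \cite{klee}; for polygons, see \cite{bdf}.

\begin{lemma}\label{lem:chain}
For all $e\ge2$ and $m\ge1$, we have $\DC^b(e+m,e)\ge m-\lfloor(m-1)/e\rfloor$.
\end{lemma}

\begin{proof}
Write $m=qe+r$ with $1\le r\le e$, so that $q=\lfloor(m-1)/e\rfloor$. We construct $e$-dimensional polytopes $R_0,\dots,R_q$ with a common vertex $u$, and with a simple vertex $v_l\ne u$ in each $R_l$.

Let $R_0$ be a product of $r$ simplices whose dimensions are positive and sum to $e$. It has $e+r$ facets. Let $u$ and $v_0$ be vertices that differ in every factor. Given $R_l$, let $y_1,\dots,y_e$ be the slacks of the inequalities tight at $v_l$. We obtain $R_{l+1}$ by adding the inequalities
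\[
y_i+(y_1+\dots+y_e)\ge\theta_i\qquad(i=1,\dots,e),
\]
where the $\theta_i$ are small and positive, with ratios close to $1$. The new hyperplanes meet in a single interior point $v_{l+1}$ of $R_l$, and only a small neighborhood of $v_l$ is affected. So $R_{l+1}$ has exactly $e$ more facets, and $R_q$ has $e+m$ facets.

The facet normals do not depend on the choice of right-hand sides. Hence the set $\G$ of circuit directions of $R_q$ is known in advance. We choose the right-hand sides inductively so that every $\G$-walk from $u$ to $v_l$ in $R_l$ has at least $L_l=r+l(e-1)$ steps. Throughout, we use Lemma~\ref{lem:generic} with $N=m$; longer walks satisfy the bound anyway.

For $l=0$, apply Lemma~\ref{lem:generic}(i) to the $r$ facets that contain $v_0$ but not $u$. Moving these facets only rescales the simplices.

For the inductive step, consider the finitely many $\G$-walks in $R_l$ that start at $u$ and have fewer than $L_l$ steps. The union of their segments is compact. It avoids $v_l$, by the inductive hypothesis and because a vertex cannot be interior to a segment. Take the $\theta_i$ so small that the new facets avoid this union and $u$, and generic in the sense of Lemma~\ref{lem:generic}. Until a $\G$-walk in $R_{l+1}$ first reaches a new facet, it runs along a $\G$-walk in $R_l$. So a walk from $u$ enters no new facet before step $L_l$. By Lemma~\ref{lem:generic}(i), a walk from $u$ to $v_{l+1}$ has at least $e$ steps that enter new facets. Its length is therefore at least $L_l+e-1=L_{l+1}$.

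Finally, $L_q=m-q$.
\end{proof}

\begin{restated}{Theorem~\ref{thm:range}}
We have $\DC^b(2d,d)\ge d+\lfloor d/39\rfloor$ for all $d\ge1$. Moreover, $\DC^b(f,d)>f-d$ whenever $40\le f-d\le\max\{d,\,d^2/156\}$.
\end{restated}

\begin{proof}
For $k=\lfloor d/39\rfloor$, the polytope $Q^k\times[0,1]^{d-39k}$ has dimension $d$, has $2d$ facets, and has circuit diameter at least $d+k$.

For the second claim, let $m=f-d$. If $40\le m\le d$, multiply $Q$ by $m-39$ simplices whose dimensions are positive and sum to $d-39$. The product has $f$ facets and circuit diameter at least $40+(m-39)=m+1$.

Now let $d<m\le d^2/156$. Then $d>156$. Write $d=78k+r$ with $0\le r\le77$, so that $k\ge2$. Put $e=d-39k$ and $m'=m-39k$; then $m'>e\ge2$. We have
\[
m\le\frac{d^2}{156}=39k^2+kr+\frac{r^2}{156}\le ke+39,
\]
and so $m'\le ke$. Lemma~\ref{lem:chain} gives an $e$-dimensional polytope $R$ with $e+m'$ facets and circuit diameter at least $m'-(k-1)$. The product $Q^k\times R$ has dimension $d$, has $f$ facets, and has circuit diameter at least $40k+m'-(k-1)=m+1$.
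\end{proof}

\section{Discussion}\label{sec:disc}

Walks along circuits satisfy the Hirsch bound if they may stop anywhere \cite{bdf}. Theorem~\ref{thm:main} shows that requiring maximal steps is already enough to break the bound, without any restriction to edges. Since edge walks are circuit walks, $Q$ is also a counterexample to the original Hirsch conjecture. The construction depends on three parameters $\delta,\tau,\epsilon$, chosen sufficiently small in this order, and on a generic perturbation. We have not computed numerical values for them.

We do not determine the order of growth of the circuit diameter. Theorem~\ref{thm:range} and Natura's bound \cite{natura} give
\[
\left\lfloor\tfrac{40}{39}\,d\right\rfloor\le\DC^b(2d,d)\le\DC(2d,d)=O(d^2\log d),
\]
and it remains open whether there is a linear upper bound. Our examples also do not cover fixed $d$ and $f\to\infty$. For edge walks, Santos \cite{santos} reaches this range by gluing projective copies of one counterexample. That argument does not carry over as it stands, because projective maps change the circuits, and because the facets of each copy create circuits that can be used in all the others.

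Finally, we have no reason to think that $39$ is the smallest dimension in which the circuit $d$-step statement fails. It holds for $d=4$ \cite{bsy}, and our results say nothing about $5\le d\le38$. By Theorem~\ref{thm:lift}, any spindle with $f-d<38$ and no direct circuit walk from one apex to the other would give a smaller counterexample. For a given rational spindle, this property can be checked by a finite search.

\end{document}
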